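\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}

\title{Linear-size encodings of tetrahedral meshes using spanning trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the connectivity of a tetrahedral mesh in $\R^3$ with $N$ elements and first Betti number $\beta$ can be stored in $O(N+\beta\log\beta)$ bits. The domain need not be convex, and the mesh need not be shape-regular or collapsible. The construction uses a spanning tree from which all other edges are recovered one at a time, each by closing a triangle or a cycle on the boundary. The encoding has three consequences. First, it compresses meshes of domains with bounded $\beta$ to a constant number of bits per element, in the worst case. Second, it determines the number of combinatorial types of meshes as $2^{\Theta(N+\beta\log\beta)}$. In particular, only exponentially many triangulated $3$-balls can be realized with straight simplices in $\R^3$, which answers Gromov's counting question for this class. Third, the upper bound extends to all connected simplicial complexes that embed linearly in $\R^3$.
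\end{abstract}

\section{Introduction}

A triangulated disc or sphere can be described with a constant number of bits per triangle. This follows from Tutte's enumeration \cite{Tutte} and underlies standard compression schemes \cite{Turan,Edgebreaker}. The corresponding statement in three dimensions is a long-standing problem with two forms. In quantum gravity and geometry, one asks whether a $3$-sphere or $3$-ball has at most exponentially many triangulations with $N$ tetrahedra \cite{ADJ,Gromov}. In geometry processing, one asks whether a tetrahedral mesh of a domain in $\R^3$ can be stored in $O(N)$ bits. Listing the vertices of all elements takes $O(N\log N)$ bits. To our knowledge, no better worst-case order has been proved for meshes of general domains, even if the domain is a ball. In this work, we settle the second form of the problem.

Spanning trees have been the main tool on both sides. Durhuus and Jonsson \cite{DJ} start from a tree of tetrahedra and repeatedly identify adjacent boundary triangles. They showed that this produces only exponentially many spheres. Benedetti and Ziegler \cite{BZ} proved that not all spheres arise in this way, and the bound was extended to larger classes in \cite{Benedetti,BP}. The same folding step drives the compression scheme of Szymczak and Rossignac \cite{SR}. When no fold is available, such schemes store an explicit pointer, see also \cite{GGS}, and the worst-case cost is again $O(N\log N)$. Without restrictions on the triangulation, the upper bounds we know of have the form $N^{cN}$ \cite{CP}.

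The result closest to ours is due to Adiprasito and Benedetti \cite{AB}. They proved an exponential bound, in every dimension, for geometric triangulations of convex balls and of space forms of bounded geometry. Their argument uses collapsibility after subdivision, and it does not extend to non-convex domains. A mesh of a ball with a knotted tunnel can remain non-collapsible after any prescribed number of barycentric subdivisions \cite{Bing,Goodrick}. Moreover, completing a mesh to a convex one can require quadratically many tetrahedra \cite{Chazelle}.

Our construction is related to the decomposition of Boon \cite{Boon}. There, spanning trees split the degrees of freedom so that a square block of the differential is invertible, and the inverse yields a Poincar\'e operator. We use a similar splitting for unknowns of a different kind: the unknown on an edge is the identity of its other endpoint. Such unknowns cannot be added, so we need the invertible block to be triangular. The triangles of the mesh do not always suffice for this, and we therefore admit cycles on the boundary as additional rows. We then prove two facts. Every mesh in $\R^3$ has a spanning tree with such a triangular block. Furthermore, the boundary rows cost $O(1)$ bits each on average, apart from a contribution of the genus, in whatever order they are needed.

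Three consequences follow. First, we obtain an encoder and a decoder that store every mesh in $O(N+\beta\log\beta)$ bits. Both run in nearly linear time for bounded $\beta$.

Second, this length is optimal up to a constant factor, so we obtain the order of the logarithm of the number of meshes for all topologies. The case $\beta=0$ answers Gromov's question for triangulated balls that have a straight realization in $\R^3$. We do not answer it for arbitrary triangulations.

Third, the manifold assumption can be dropped. Gromov and Nabutovsky asked whether an exponential bound already follows if short cycles generate the first homology \cite{Gromov}. We show that it does for simplicial complexes in $\R^3$ whose triangles generate all cycles.

Several further ideas are borrowed. Sweeping a complex by a linear function goes back at least to Chillingworth \cite{Chillingworth}, and Dey \cite{Dey} used it to compute homology in $\R^3$. Representing homology classes on the boundary is the approach of \cite{HO}. The link between collapsibility and the termination of tree-cotree elimination is discussed in \cite{PGS}. Finally, our amortized analysis uses a sum of logarithms as its potential, as in \cite{ST}.

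The paper proceeds as follows. Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:resolving} introduces \emph{resolving} spanning trees and shows that every mesh has one. Section~\ref{sec:encoding} constructs the encoding. We count meshes in Section~\ref{sec:count} and general complexes in Section~\ref{sec:complexes}. Section~\ref{sec:conclusion} lists the questions that remain open.

\subsection{Preliminaries and notation}
\label{sec:prelim}

Logarithms are to base two, $0\log0:=0$, and all implied constants are absolute. Chains and homology have coefficients in $\mathbb{Z}/2$. The \emph{type} of a simplicial complex is its isomorphism class as an abstract complex. A complex is \emph{geometric} if it consists of straight simplices in $\R^3$, any two of which meet in a common face or not at all.

A \emph{triangulation} $\M$ is a finite simplicial complex whose underlying space is a compact, connected, oriented $3$-manifold. We write $N$ for its number of tetrahedra, so it has $O(N)$ simplices. Its boundary $\Sigma$ is a closed oriented surface, possibly empty or disconnected. We let $E\le6N$ be the number of edges of $\Sigma$ and $g\le E$ the sum of the genera of its components. The link of each vertex of $\M$ is a triangulated $2$-sphere or disc.

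\begin{definition}
A \emph{mesh} is a geometric triangulation. Its underlying space is denoted by $\Omega\subset\R^3$ and its first Betti number by $\beta$.
\end{definition}

For a mesh, Alexander duality gives $\beta=g$. We use two standard codes. A connected planar map with $s$ edges and a distinguished directed edge can be stored in $O(s)$ bits \cite{Turan}. An integer $t\ge1$ can be stored in at most $2\log t+1$ bits by a prefix-free code \cite{Elias}. Prefixing $s$ makes the first code prefix-free as well.

\section{Resolving spanning trees}
\label{sec:resolving}

We first state the property of a spanning tree that the decoder needs. We then verify it for meshes and give further examples.

\subsection{A resolving tree}

Let $T$ be a spanning tree of the edge graph of $\M$, with a chosen root. Let $p$ map each vertex to the $1$-chain given by its tree path from the root. This is the transpose of the lowest-degree Poincar\'e operator of \cite{Boon}. For an edge $e\notin T$, the chain
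\begin{equation}\label{eq:fundamental}
z_e:=(I-p\partial)e
\end{equation}
is the unique cycle that consists of $e$ and edges of $T$.

\begin{definition}\label{def:resolving}
A cycle is \emph{admissible} if it is the boundary of a triangle of $\M$ or a simple edge cycle in $\Sigma$. The tree $T$ is \emph{resolving} if the edges outside $T$ can be ordered as $e_1,\dots,e_q$ so that each $e_i$ lies on an admissible cycle $\gamma_i$ whose other edges belong to $T\cup\{e_1,\dots,e_{i-1}\}$.
\end{definition}

If we attach a $2$-cell along each $\gamma_i$, then the block of the coboundary operator from the edges outside $T$ to these cells is triangular with unit diagonal. Definition~\ref{def:resolving} is thus a triangular version of the invertibility condition in \cite[Sec.~2]{Boon}. We use it in the following form.

\begin{lemma}\label{lem:progress}
The tree $T$ is resolving if and only if, for every proper subset $A\supseteq T$ of the edges of $\M$, some admissible cycle has exactly one edge outside $A$.
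\end{lemma}
\begin{proof}
If $T$ is resolving, take $\gamma_i$ for the first $i$ with $e_i\notin A$. Conversely, construct $e_i$ and $\gamma_i$ by applying the condition to $A=T\cup\{e_1,\dots,e_{i-1}\}$.
\end{proof}

\subsection{Main example: meshes in $\R^3$}

\begin{example}[The sweep tree]\label{ex:sweep}
Let $\M$ be a mesh and $h$ a linear function that takes distinct values at the vertices. Order the vertices so that $h(v_1)<h(v_2)<\cdots$. Let $\M_j$ and $\Sigma_j$ consist of the simplices of $\M$ and $\Sigma$, respectively, whose vertices are among $v_1,\dots,v_j$. Starting from the empty set, we extend a spanning forest of $\M_{j-1}$ to one of $\M_j$, for each $j$. The result is a spanning tree $T$ such that
\begin{equation}\label{eq:filtered}
T\cap\M_j\ \text{ contains a spanning tree of each component of }\M_j .
\end{equation}
\end{example}

The embedding enters our argument only through the next lemma.

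\begin{lemma}\label{lem:onto}
For each $j$, the inclusion induces a surjection $H_1(\Sigma_j)\to H_1(\M_j)$.
\end{lemma}
\begin{proof}
Choose a level $a$ such that exactly $v_1,\dots,v_j$ lie in the half-space $H:=\{h\le a\}$, and none lies on its boundary. Every simplex is the join of its face inside $H$ and its face outside $H$. Sliding along the join segments gives a deformation retraction of the pair $(\Omega\cap H,\Sigma\cap H)$ onto $(\M_j,\Sigma_j)$.

Let $\Omega'$ be the closure of $\R^3\setminus\Omega$. The polyhedra $\Omega\cap H$ and $\Omega'\cap H$ cover $H$ and intersect in $\Sigma\cap H$. The Mayer--Vietoris sequence contains
\[
H_1(\Sigma\cap H)\to H_1(\Omega\cap H)\oplus H_1(\Omega'\cap H)\to H_1(H)=0 ,
\]
and the claim follows.
\end{proof}

\begin{lemma}\label{lem:resolving}
The tree from Example~\ref{ex:sweep} is resolving.
\end{lemma}
\begin{proof}
We verify the condition of Lemma~\ref{lem:progress}. Let $A\supseteq T$ be a proper subset of the edges, and let $j$ be minimal such that $\M_j$ has an edge $e\notin A$. Let $c$ be the $1$-cochain on $\M_j$ that equals one precisely on the edges outside $A$. By minimality, all these edges are incident to $v_j$. Hence
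\begin{equation}\label{eq:two}
\text{every simple cycle in $\M_j$ has at most two edges outside $A$.}
\end{equation}

If a triangle of $\M_j$ has exactly one edge outside $A$, we are done. Otherwise, each triangle has zero or two such edges, so $c$ is a cocycle on $\M_j$.

By \eqref{eq:filtered}, the cycle $z_e$ from \eqref{eq:fundamental} lies in $\M_j$. Since $T\subseteq A$, we have $c(z_e)=1$. Lemma~\ref{lem:onto} provides a cycle $z$ in $\Sigma_j$ that is homologous to $z_e$ in $\M_j$, so $c(z)=1$. Now $z$ is a sum of simple cycles in $\Sigma_j$, and one of these, say $\gamma$, satisfies $c(\gamma)=1$. By \eqref{eq:two}, the admissible cycle $\gamma$ has exactly one edge outside $A$.
\end{proof}

\subsection{Additional examples}

\begin{example}[Collapsible triangulations]
Suppose that $\M$ is collapsible, possibly after the removal of one open tetrahedron. The collapses can be performed in order of decreasing dimension. Once all triangles are gone, a spanning tree remains. Reading the edge-triangle collapses backwards shows that this tree is resolving, with triangles only. This class includes the locally constructible spheres of \cite{DJ}, by the characterization in \cite{BZ}.
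\end{example}

\begin{example}[Hyperbolic meshes]
Geodesic simplices in hyperbolic $3$-space are straight in the Klein model. Lemma~\ref{lem:resolving} therefore applies to geodesic triangulations of compact polyhedral domains in that space.
\end{example}

\section{The encoding}
\label{sec:encoding}

Let $\M$ be a triangulation with a resolving tree $T$. The code has two parts. The first describes the vertex links and the tree, and the second supplies the edges that close cycles on the boundary.

\subsection{Links and triangles}

We call the nodes of the link of $v$ the \emph{half-edges} at $v$. Each edge $vw$ corresponds to two half-edges, one at $v$ and one at $w$. We say that the edge is \emph{known} if the decoder knows that these two belong together. We call the edges of the link of $v$ the \emph{corners} at $v$. They correspond to the triangles that contain $v$.

\begin{lemma}\label{lem:links}
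There is a prefix-free string of $O(N)$ bits from which the decoder obtains all oriented vertex links, such that:
\begin{enumerate}
\item[(i)] the edges of $T$ are known;
\item[(ii)] if two edges of a triangle are known, then the third becomes known without further input;
\item[(iii)] if all edges are known, then the type of $\M$ is determined.
\end{enumerate}
\end{lemma}
\begin{proof}
The links are connected planar maps with $O(N)$ edges in total. We store them, and mark the outer face of those that are discs. The code of a link fixes an order on its nodes and directed edges, so marking any subset of these costs $O(N)$ bits in total.

For (i), we start the code of each link at the half-edge that leads to the parent in $T$, and mark the half-edges that lead to children. We list the links in depth-first order, visiting children in the order of the marked half-edges. The decoder can then retrace the search.

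For (ii), consider an edge $vw$. The corners incident to its half-edge at $v$ correspond to the triangles containing $vw$, and so do the corners incident to its half-edge at $w$. The two cyclic orders are opposite, because $\M$ is oriented. For each edge, we choose one triangle containing it and mark the corresponding directed link edge at both half-edges. Once $vw$ is known, the marks and the cyclic orders determine the bijection between the two sets of corners.

Now let $uvw$ be a triangle in which $uv$ and $uw$ are known. From its corner at $u$, the two bijections give its corners at $v$ and $w$. The other ends of these corners are the two half-edges of $vw$.

For (iii), each triangle in the link of $v$ has three half-edges as its nodes. Their partners identify the other three vertices of the corresponding tetrahedron.
\end{proof}

The string also fixes an order on all half-edges, which we use to break ties below.

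\subsection{Cycles on the boundary}

Let $D$ be the set of the $2E$ half-edges of $\Sigma$. Those at a vertex $v$ form the boundary cycle of the link of $v$. Hence the decoder knows the permutation $\sigma$ of $D$ that rotates the half-edges around each vertex of the oriented surface $\Sigma$.

For a set $B$ of edges of $\Sigma$, let $\alpha_B$ exchange the two half-edges of each edge in $B$ and fix all others. The cycles of $\sigma\alpha_B$ are the \emph{faces} of $B$. The \emph{components} of $B$ are those of the graph formed by $B$ and all vertices of $\Sigma$. Each face lies within one component. Euler's formula
\[
\#\text{vertices}-|B|+\#\text{faces}=2\,\#\text{components}-2g(B)
\]
defines the genus $g(B)$, which is $0$ for the empty set and $g$ for the full edge set.

Inserting an edge into $B$ multiplies $\sigma\alpha_B$ by a transposition. There are three cases.
\begin{itemize}
\item \emph{Split.} The half-edges lie in the same face. This face is cut in two, and $g(B)$ is unchanged.
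\item \emph{Join.} They lie in different components. Two faces merge, and $g(B)$ is unchanged.
\item \emph{Handle.} They lie in different faces of one component. Two faces merge, and $g(B)$ increases by one.
\end{itemize}
In particular, any sequence of insertions contains at most $g$ handles.

We call $B$ \emph{saturated} if no edge of $\Sigma$ outside $B$ has both half-edges in the same face. The empty set is saturated, since its faces are the vertices of $\Sigma$. The following operation restores this property after an insertion.

\begin{definition}[Update]\label{def:update}
Let $B$ be saturated and let $e\notin B$ be an edge of $\Sigma$. Its half-edges lie in different faces, which we write as $(x_1,\dots,x_\ell)$ and $(y_1,\dots,y_m)$ with $e=\{x_\ell,y_m\}$. Inserting $e$ merges them into $(x_1,\dots,x_\ell,y_1,\dots,y_m)$.

Choose an inclusion-maximal family of edges $\{x_{i_s},y_{j_s}\}$, $1\le s\le r$, of $\Sigma$ outside $B\cup\{e\}$ with
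\[
0=:i_0<i_1<\dots<i_r<i_{r+1}:=\ell,\qquad m=:j_0>j_1>\dots>j_r>j_{r+1}:=0 .
\]
The \emph{update by $e$} inserts $e$ and then these $r$ edges.
\end{definition}

The $r$ additional edges do not cross, so each is a split. They cut the merged face into the $r+1$ faces
\begin{equation}\label{eq:faces}
\{x_i: i_s<i\le i_{s+1}\}\cup\{y_j: j_{s+1}<j\le j_s\},\qquad 0\le s\le r .
\end{equation}
Let $u_s:=i_{s+1}-i_s$ and $w_s:=j_s-j_{s+1}$, so that these faces have lengths $L_s:=u_s+w_s$. Let $s^*$ be an index for which $L_s$ is largest.

The \emph{message} of the update consists of $r$ and $s^*$ in unary, followed by $u_s$ and $w_s$ for all $s\ne s^*$. The two omitted numbers follow from $\sum_su_s=\ell$ and $\sum_sw_s=m$. Thus, a decoder that knows $B$ and $e$ learns the $r$ additional edges from the message.

\begin{lemma}\label{lem:amortized}
In any sequence of updates that starts from $B=\emptyset$, the set $B$ remains saturated. The total length of the messages is at most $24E+4g\log(2E)$.
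\end{lemma}
\begin{proof}
Suppose that, after an update, an edge outside $B$ has both half-edges in one face. This must be one of the faces \eqref{eq:faces}. Since $B$ was saturated before the update, the edge has the form $\{x_i,y_j\}$. Its half-edges differ from those of the inserted edges, so $i_s<i<i_{s+1}$ and $j_{s+1}<j<j_s$. This contradicts the maximality of the family.

For the length, we introduce the potential
\[
\Psi:=\sum_{\text{faces }f}\log|f|,\qquad 0\le\Psi\le 2E .
\]
An update changes it by $\Delta\Psi=\sum_s\log L_s-\log\ell-\log m$. Since $L_{s^*}\ge(\ell+m)/(r+1)$, we obtain
\[
\sum_{s\ne s^*}\log L_s\le\Delta\Psi+\log\frac{\ell m}{\ell+m}+\log(r+1)\le\Delta\Psi+\log\min(\ell,m)+r .
\]
The length of the message is therefore at most
\begin{equation}\label{eq:message}
2(r+1)+\sum_{s\ne s^*}(4\log L_s+2)\le(8r+2)+4\Delta\Psi+4\log\min(\ell,m).
\end{equation}

We sum the three terms on the right over all updates. Each update inserts $r+1$ edges, so the first term contributes at most $8E$. The second telescopes and contributes at most $8E$.

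For the third term, we distinguish whether $e$ is a handle or a join. The handles contribute at most $4g\log(2E)$. For the joins, define the size of a component as the number of half-edges at its vertices. If a join connects components of sizes $a\le b$, then $\min(\ell,m)\le a$. The function $F(t):=t-1-\log t$ is non-negative on the positive integers. Moreover, $a+b\le2b$ implies
\[
F(a)+F(b)+\log a\le F(a+b).
\]
By induction, the joins that build a component of size $t$ satisfy $\sum\log\min(\ell,m)\le F(t)\le t$. The sizes add up to $2E$, so the joins contribute at most $8E$ to \eqref{eq:message}.
\end{proof}

\subsection{The decoder}

We now combine the two parts.

\begin{theorem}\label{thm:code}
The type of every triangulation with a resolving spanning tree can be stored in at most $6g\log g+O(N)$ bits.
\end{theorem}
\begin{proof}
The decoder first reads the string from Lemma~\ref{lem:links}. It maintains the set $A$ of known edges and a saturated set $B\subseteq A$ of boundary edges. Initially, $A=T$ and $B=\emptyset$. As long as some half-edge is unpaired, it performs the first applicable step from the following list.
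\begin{enumerate}
\item If an edge $e\in A$ lies in $\Sigma$ but not in $B$, read the message of the update by $e$. Perform the update, and add the inserted edges to $A$.
\item If a triangle has exactly two edges in $A$, add its third edge to $A$, using Lemma~\ref{lem:links}(ii).
\item Otherwise, read the indices in $D$ of the two half-edges of a new edge, and add this edge to $A$.
\end{enumerate}
The decoder can tell from its own data which step applies, and it resolves choices by a fixed rule. The encoder simulates the decoder and writes the bits that it requests.

It remains to specify the edge in Step~3. At that point, $B$ consists of all edges of $A$ that lie in $\Sigma$. By Lemma~\ref{lem:progress}, an admissible cycle has exactly one edge $e\notin A$. This cycle does not bound a triangle, because Step~2 does not apply. Thus it lies in $\Sigma$, and the endpoints of $e$ belong to the same component of $B$. Since $B$ is saturated, the half-edges of $e$ lie in different faces. The encoder writes this edge $e$.

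If the process continues, its next step is the update by $e$, which inserts a handle. In any case, adding $e$ to $B$ increases $g(B)$. Hence Step~3 occurs at most $g$ times, and it reads at most $2g\lceil\log(2E)\rceil$ bits in total.

Every step enlarges $A$ or $B$, so the process ends with all edges known. By Lemma~\ref{lem:links}(iii), the type of $\M$ is then determined. Adding the bounds from Lemmas~\ref{lem:links} and~\ref{lem:amortized}, the code has length at most $6g\log(2E)+O(N)$. Finally, $g\log(2E/g)\le2E$ and $E\le6N$ give the stated bound.
\end{proof}

Together with Lemma~\ref{lem:resolving} and $g=\beta$, this yields our main result.

\begin{corollary}\label{cor:mesh}
The type of every mesh with $N$ tetrahedra and first Betti number $\beta$ can be stored in at most $6\beta\log\beta+O(N)$ bits. The decoder does not use vertex coordinates.
\end{corollary}

\begin{remark}[Running time]
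Store each face in a balanced tree, so that merging, splitting and indexing take $O(\log N)$ time. Whenever an edge becomes known, inspect the triangles around it. The decoder then runs in $O(N\log N)$ time.

The encoder finds the family in Definition~\ref{def:update} by a greedy scan of the shorter face. These scans visit $O(N\log N)$ half-edges over all joins and $O(\beta N)$ over all handles. Each edge for Step~3 is found by one scan of $\Sigma$. Encoding therefore takes $O(N(\beta+\log N)\log N)$ time.
\end{remark}

\section{The number of meshes}
\label{sec:count}

We next show that Corollary~\ref{cor:mesh} is optimal up to a constant factor. Let $t(N,\beta)$ be the number of types of meshes with at most $N$ tetrahedra and first Betti number $\beta$.

\begin{theorem}\label{thm:count}
There is a constant $C$ such that, for all $\beta\ge0$ and $N\ge C(\beta+1)$,
\[
\max\{N/2,\ \beta\log\beta-C(\beta+1)\}\le\log t(N,\beta)\le6\beta\log\beta+CN .
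\]
In particular, $t(N,\beta)=2^{\Theta(N+\beta\log\beta)}$ in this range. The upper bound holds for all $N$.
\end{theorem}
\begin{proof}
Each string decodes to at most one type, so the upper bound follows from Corollary~\ref{cor:mesh}. We prove the two lower bounds separately.

First, let $\pi$ be a permutation of $\{1,\dots,\beta+1\}$. Join $(i,0,0)$ to $(0,\pi(i),1)$ by a segment, for each $i$. At height $z$, any two of these segments are at distance at least $\max(z,1-z)\ge1/2$. Translating a fixed horizontal triangle of diameter less than $1/2$ along the segments thus produces disjoint prisms. We divide each prism into three tetrahedra.

In the plane $z=0$, we triangulate a large triangle with $O(\beta+1)$ triangles, so that the lower ends of the prisms are among them and lie in its interior. We then form the cone with an apex below the plane. We do the same above the plane $z=1$. The two cones do not depend on $\pi$.

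The result is a mesh with $N_0=O(\beta+1)$ tetrahedra and first Betti number $\beta$. Fix a reference tetrahedron in each cone. Given the type of the mesh and the ordered vertices of these two tetrahedra, all vertices of both cones are identified by passing through adjacent tetrahedra. The prisms then determine $\pi$. Hence
\[
t(N,\beta)\ge(\beta+1)!\,/\,(24N_0)^2 ,
\]
whose logarithm is at least $\beta\log\beta-O(\beta+1)$.

Second, fix one of these meshes and one of its tetrahedra. Subdivide this tetrahedron at an interior point, then subdivide one of the four new tetrahedra, and continue for $k:=\lfloor(N-N_0)/3\rfloor$ steps in total. There are $4^{k-1}$ sequences of choices.

The sequence is determined by the type of the result, the four original vertices, and the first new vertex. Indeed, the next tetrahedron to be subdivided is the one among the four new ones that is absent from the final mesh. Its new vertex is the only vertex not yet listed that is adjacent to all four of its vertices. Therefore $t(N,\beta)\ge4^{k-1}/(4N)^5$, which exceeds $2^{N/2}$ if $C$ is large enough.
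\end{proof}

\begin{corollary}
Each of the following classes contains at most $2^{O(N)}$ types with $N$ tetrahedra:
\begin{enumerate}
\item[(i)] triangulated $3$-balls that have a geometric realization in $\R^3$;
\item[(ii)] triangulated $3$-spheres in which the simplices not containing some vertex have a geometric realization in $\R^3$.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (i) is the case $\beta=0$. In (ii), these simplices form a ball, and the sphere is recovered by adding the cone over its boundary.
\end{proof}

\section{Arbitrary simplicial complexes in $\R^3$}
\label{sec:complexes}

We now remove the manifold assumption. A triangulation of the entire complement may be too large \cite{Chazelle}, so we mesh only a thin neighborhood of the $2$-skeleton $K^{(2)}$ of a complex $K$.

\begin{lemma}\label{lem:thicken}
Let $K$ be a connected geometric complex with $n$ simplices. There is a mesh $\M$ with $O(n)$ tetrahedra that forms a regular neighborhood of $K^{(2)}$ and contains a subdivision of $K^{(2)}$ as a subcomplex.
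\end{lemma}
\begin{proof}
We cover $K^{(2)}$ by three families of polyhedra, each much thinner than the previous one.
\begin{itemize}
\item For each vertex $v$, let $Q_v$ be a small tetrahedron with $v$ in its interior. We choose the $Q_v$ pairwise disjoint and such that $Q_v$ meets only simplices containing $v$. We also require that each edge at $v$ leaves $Q_v$ through the relative interior of a facet.

\item For each edge $e=vw$, let $Q_e$ be a thin triangular prism around $e$, cut off by the planes of the facets through which $e$ leaves $Q_v$ and $Q_w$. If the prisms are thin enough, they are pairwise disjoint and their ends lie inside these facets. Moreover, $Q_e$ then meets no other $Q_u$, and only simplices containing $e$.

\item For each triangle $f$ with unit normal $\nu$, let $Q_f$ be the closure of the slab $f+[-\varepsilon,\varepsilon]\nu$ minus the six polytopes of its vertices and edges. The union of these six contains $\partial f$ in its interior. Thus, for small $\varepsilon$, the $Q_f$ are pairwise disjoint, and $Q_f$ meets no other polytope and no other simplex of $K^{(2)}$.
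\end{itemize}
These polyhedra have disjoint interiors, and their union is a neighborhood of $K^{(2)}$.

Each $Q_f$ is a union of cells in an arrangement of $O(1)$ planes, namely the plane of $f$ and the facet planes of the slab and of the six polytopes. The barycentric subdivision of these cells triangulates $Q_f$ with $O(1)$ simplices.

Next, consider a facet of some $Q_e$. Its sides, the simplices already constructed in it, and its intersection with $K^{(2)}$ form a plane straight-line graph. We complete this graph to a triangulation of the facet without adding vertices. Afterwards, we treat the facets of the $Q_v$ in the same way. Finally, we triangulate $Q_e$ as a cone from an interior point on $e$, and $Q_v$ as a cone from $v$. Inside these polytopes, $K^{(2)}$ is a cone from the same point, so it is subdivided by a subcomplex.

The number of simplices in $Q_v$ or $Q_e$ is at most a constant times the number of simplices of $K$ that contain $v$ or $e$. We have thus triangulated a neighborhood of $K^{(2)}$ with $O(n)$ simplices. In its second barycentric subdivision, the closed tetrahedra that meet $K^{(2)}$ form a regular neighborhood \cite[Ch.~3]{RS}. This is a compact connected $3$-manifold, and we take it as $\M$.
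\end{proof}

\begin{theorem}\label{thm:complexes}
The number of types of connected geometric complexes in $\R^3$ with at most $n$ simplices and first Betti number $\beta$ is at most $2^{O(n)}\beta^{6\beta}$.
\end{theorem}
\begin{proof}
Let $\M$ be the mesh from Lemma~\ref{lem:thicken}. It deformation retracts onto $K^{(2)}$, so its first Betti number is $\beta$. Each open simplex of $\M$ either lies in one open simplex of $K$ or is disjoint from $K$. We label it by the dimension of that simplex, or by $\infty$ in the second case.

An open simplex of $K$ of dimension at most two lies in $\M$. A tetrahedron of $K$ meets $\M$ in a regular neighborhood of its boundary, which is a collar. Hence every open simplex of $K$ meets $\M$ in a non-empty connected set.

It follows that the $d$-simplices of $K$ correspond to the connected components of the part of $\M$ with label $d$. One simplex of $K$ is a face of another precisely if some simplex of $\M$ in the second has a face in the first. The labeled type of $\M$ therefore determines the type of $K$. There are $2^{O(n)}$ labelings, and Theorem~\ref{thm:count} concludes the proof.
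\end{proof}

For $\beta=0$, this gives an exponential bound under a purely homological assumption. It also covers complexes whose simplices have to be bent in order to fit in $\R^3$.

\begin{corollary}\label{cor:bent}
At most $2^{O(n)}$ types of connected complexes with vanishing first Betti number have a subdivision with at most $n$ simplices that can be realized geometrically in $\R^3$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:complexes} to the subdivision. Label each of its simplices by the dimension of the original open simplex that contains its interior. The original complex is recovered from the labels as above.
\end{proof}

\section{Concluding remarks}
\label{sec:conclusion}

We have shown that every tetrahedral mesh in $\R^3$ has a spanning tree whose complementary edges can be eliminated in triangular order, once cycles on the boundary are admitted. The boundary surface then allows these eliminations to be recorded in $O(N+\beta\log\beta)$ bits. This bound is optimal up to a constant factor, and it extends to all connected geometric complexes in $\R^3$.

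Gromov's question remains open for arbitrary triangulations of the $3$-ball and the $3$-sphere, because these need not have a geometric realization. Corollary~\ref{cor:bent} does restrict possible counterexamples. For any fixed $\lambda$, all but exponentially many members of a superexponential family of $3$-balls must need more than $\lambda N$ linear pieces in every piecewise linear embedding in $\R^3$.

Two quantitative questions also remain. Theorem~\ref{thm:count} places the coefficient of $\beta\log\beta$ between $1$ and $6$, and we do not know its value. Finally, we have neither implemented the scheme nor optimized the number of bits per element, so its practical comparison with \cite{GGS,SR} is left for future work.

\end{document}
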